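\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bU}{\underline{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\mbi}{\mathbf{i}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{thm}{Theorem}
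\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\title[Roll waves in the plane]{Asymptotic stability of inviscid roll waves\\ in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the discontinuous periodic roll waves of the Saint-Venant system in the plane, we prove that diffusive spectral stability implies nonlinear asymptotic stability under localized two-dimensional perturbations. No new shock forms, and the infinitely many curved fronts return uniformly to their unperturbed positions. The main ingredients are a nonlinear high-frequency damping estimate, valid across sonic lines, turning points and glancing rays and deduced from the location of the spectrum alone, and a normal form built on non-periodic wave trains. We also obtain an explicit high-frequency stability index. It shows, unconditionally, that every roll wave with Froude number close to $2$ is spectrally unstable in two dimensions.
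\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overall motivation}

One would like to read the large-time dynamics near a traveling wave from its spectrum. For discontinuous waves of hyperbolic balance laws this has been done for scalar equations \cite{DR1,DR2}, for hydraulic shocks \cite{YZ1}, for Riemann shocks of general systems by Faye and Rodrigues \cite{FR}, and very recently for relaxation shocks with a subshock \cite{ABYZ}. These results on systems are one-dimensional and concern a single shock in a non-characteristic profile. Five further difficulties are singled out in \cite{FR}: non-constant profiles, periodic profiles, characteristic points, several space dimensions, and sources with non-isolated zeros.

Roll waves, the trains of bores that run down spillways, present all five at once. They were constructed by Dressler \cite{Dr}. Their one-dimensional spectrum is studied in \cite{No,JNRYZ}, and Rodrigues and Zumbrun \cite{RZ} have proved one-dimensional linear damping estimates. For their smooth viscous counterparts there is a complete one-dimensional theory \cite{JZN,JNRZ}. In two dimensions, Yang and Zumbrun \cite{YZ2} have computed stability diagrams from low and medium frequencies, and found that transverse perturbations shrink the stable region considerably. They ask whether high transverse frequencies may also be unstable. At the nonlinear level, the only two-dimensional theory known to us that applies to roll waves is the short-time one of Majda and M\'etivier \cite{Ma,Me}.

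We prove here a Lyapunov-type theorem for roll waves in the plane, and we answer the question of \cite{YZ2}.

\subsection{Main statements}

We scale the depth at the sonic point to $1$, move with the wave, and let the $x$-axis point uphill. With depth $h$, velocity $\mathbf u=(u,v)$, Froude number $F>2$ and $c:=F+1$, the Saint-Venant system is
\begin{equation}\label{SV}
\partial_th+\Div(h\mathbf u)=0,\qquad
\partial_t(h\mathbf u)+\Div(h\mathbf u\otimes\mathbf u)+\nabla\frac{h^2}{2}
=-F^2h\,\mathbf e_x-|\mathbf u-c\,\mathbf e_x|(\mathbf u-c\,\mathbf e_x).
\end{equation}
We write it as $\partial_tf_0(U)+\partial_xf_1(U)+\partial_yf_2(U)=g(U)$ with $U=(2\sqrt h,u,v)$. A \emph{roll wave} is a steady $X$-periodic solution given on $I=[0,X]$ by $\bU=(2a,w,0)$, where
\begin{equation}\label{profile}
a=\sqrt H,\qquad w=\frac1H,\qquad H'=-\frac{F^2H^2-(2F+1)H+1}{H^2+H+1}.
\end{equation}
The depth decreases from $H(0)=H_+>1$ to $H(X)=H_-\in(H_{\rm hom},1)$, where $H_{\rm hom}$ is the larger root of the numerator, and the jump condition is $H_+H_-(H_++H_-)=2$. One has $c-w>0$. The speed $w-a$ vanishes at the sonic point $x_s$, where $H=1$, and
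\[
\kappa:=(w-a)'(x_s)=\tfrac12F(F-2)>0 .
\]

We look for solutions with shocks at $x=jX+\psi_j(t,y)$, $j\in\Z$. Set $(\delta\psi)_j=\psi_{j+1}-\psi_j$ and $\Psi_j=\psi_j+\frac xX(\delta\psi)_j$, and let $\bU(x)+V_j(t,x,y)$, $x\in I$, be the value of the solution at $(t,jX+x+\Psi_j,y)$. With $U=\bU+V$ and $J=1+\partial_x\Psi$, the equations and the Rankine--Hugoniot conditions become
\begin{equation}\label{NL}
\left\{\begin{aligned}
&\partial_t(Jf_0(U))+\partial_x\mathfrak f+\partial_y(Jf_2(U))-Jg(U)=0,\\
&[\mathfrak f]=0,
\end{aligned}\right.
\qquad \mathfrak f:=f_1(U)-\Psi_tf_0(U)-\Psi_yf_2(U),
\end{equation}
where $[\phi]_j=\phi_j|_{x=0}-\phi_{j-1}|_{x=X}$. Norms are taken on $\Z\times I\times\R$, with the counting measure on $\Z$. We put
\[
Z:=(V,\delta\psi,\partial_t\psi,\partial_y\psi).
\]

Let $\cL(V,\psi)$ be the linearization at zero of the two left-hand sides of \eqref{NL}. A number $\lambda$ with $\Re\lambda>-\kappa/2$ is an \emph{eigenvalue at} $(\xi,\eta)\in[-\pi,\pi]\times\R$ if $\cL$ annihilates some nonzero $e^{\lambda t+\mbi j\xi+\mbi\eta y}(V(x),\psi)$ with $V\in H^1(I)$. For small $(\lambda,\eta)$, the solutions of this form of the interior equation make up a three-dimensional space with an analytic basis; see Section~\ref{s:prelim}. The determinant $\mathcal D(\lambda,\xi,\eta)$ of the three jump conditions on this basis is the periodic Evans--Lopatinski\u{\i} determinant of \cite{JNRYZ,YZ2}. It always vanishes when $\lambda=\eta=0$, and it vanishes to second order at the origin. We call the wave \emph{diffusively spectrally stable} if the following hold.
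\begin{itemize}
\item[(D1)] For some $\theta\in(0,\kappa/2)$, every eigenvalue $\lambda$ at any $(\xi,\eta)$ satisfies
\[
\Re\lambda\le-\theta\min(1,|\lambda|^2+\eta^2).
\]
\item[(D2)] $\partial_\lambda\mathcal D(0,\xi,0)\ne0$ for $\xi\neq0$, and $\partial_\lambda^2\mathcal D$, $\partial_\lambda\partial_\xi\mathcal D$, $\partial_\eta^2\mathcal D$ are nonzero at the origin.
\end{itemize}

Smooth data $(V_0,\psi_0)$ are \emph{compatible} if they are the initial values of a formal power series in $t$ that solves \eqref{NL}. This is so, for instance, when $\psi_0=0$ and $V_0$ vanishes near the shocks.

\begin{thm}\label{th:main}
Consider a roll wave satisfying {\rm(D1)--(D2)}. For any $\sigma>0$, $m\in\mathbb N$ and $R_0>0$ there exist $N\in\mathbb N$ and positive $\epsilon_0$, $C$ with the following property. If $(V_0,\psi_0)$ is smooth, compatible, supported in $|j|+|y|\le R_0$, and
\[
\cE_0:=\|(V_0,\psi_0)\|_{H^{N+2}}\le\epsilon_0,
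\]
then \eqref{NL} has a global smooth solution with these data, and for $t\ge0$
\[
\|Z(t)\|_{H^m}\le C\cE_0\,(1+t)^{-\frac14+\sigma},\qquad
\|(V,\psi)(t)\|_{W^{m,\infty}}\le C\cE_0\,(1+t)^{-\frac12+\sigma}.
\]
\end{thm}

Up to $\sigma$, these are the rates of the heat equation in the single variable $y$. This reflects the fact that $0$ is an eigenvalue at $(\xi,0)$ for all $\xi$.

\begin{thm}\label{th:onset}
There exists $F_0>2$ such that every roll wave with $2<F<F_0$ is spectrally unstable in two dimensions. More precisely, for such a wave there is $\gamma>0$ such that, for every sufficiently large $\eta$, there is an eigenvalue with $\Re\lambda>\gamma$ at some $(\xi,\eta)$.
\end{thm}

The spectrum in a channel with walls is obtained by restricting $\eta$ to a lattice \cite{YZ2}. The instability is therefore present in every channel, however narrow.

\begin{rmk}
As in \cite{FR}, spectral stability is a hypothesis of Theorem~\ref{th:main}, and we do not prove it for any specific wave. The evidence for it is numerical: \cite{YZ2} exhibits a region of parameters, reaching $F\approx4.8$, with no unstable low or medium frequency. Theorem~\ref{th:onset} removes a neighborhood of $F=2$ from that region. Elsewhere, high frequencies are decided by the explicit index of Section~\ref{s:index}; see also Remark~\ref{r:long}.
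\end{rmk}

We borrow from \cite{FR} the two-tier scheme of proof, in which linear decay estimates that lose derivatives are combined with a nonlinear damping estimate extracted from the spectral assumption. Each tier meets a new obstacle.

At high frequency the system can no longer be diagonalized, since acoustic rays turn, graze the shocks, or emanate from the sonic lines. Rather than building a symmetrizer, we argue by contradiction with microlocal defect measures \cite{Ge,Ta}, in the spirit of \cite{GL,Bu}. Rays that come from a sonic line carry no $H^1$ energy. This is the mechanism used in one dimension in \cite{DR2,RZ}, and it is akin to the red-shift effect \cite{DaR}. At most one acoustic ray and one vortical ray are then left to cross a cell, so that everything reduces to a $2\times2$ matrix. Turning points play a similar role in Erpenbeck's spectral theory of detonations \cite{LWZ}.

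At low frequency the decay is too slow for general quadratic terms. We remove the worst ones by means of an infinite-dimensional family of exact non-periodic wave trains. The others are handled by conservation of mass and by the symmetry $y\mapsto-y$.

\subsection{Outline and perspectives}

Section~\ref{s:prelim} recalls the short-time theory and studies the sonic point and the low frequencies. Section~\ref{s:hf} deals with high frequencies, and Section~\ref{s:lin} with linear decay. Theorem~\ref{th:main} is proved in Section~\ref{s:nl}, and Theorem~\ref{th:onset} in Appendix~\ref{s:onset}.

Our decay argument uses localization in $y$, so it does not cover channels. For larger systems, the passage from spectral radii to norms in Lemma~\ref{l:alg} would have to be reconsidered; see \cite{RZ}.

\section{Preliminary spectral analysis}\label{s:prelim}

\subsection{Linearization and short-time theory}

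In terms of Alinhac's good unknown \cite{Al} $W=V-\Psi\bU'$, the interior part of $\cL(V,\psi)$ is $D_Uf_0(\bU)LW$, where $L=\partial_t+\A\partial_x+\B\partial_y+\E$ and
\[
\A=\begin{pmatrix}w&a&0\\a&w&0\\0&0&w\end{pmatrix},\quad
\B=\begin{pmatrix}0&0&a\\0&0&0\\a&0&0\end{pmatrix},\quad
\E=\begin{pmatrix}\frac{w'}2&2a'&0\\ a'+\frac{a(c-w)^2}{H^2}&w'+\frac{2(c-w)}H&0\\0&0&\frac{c-w}H\end{pmatrix}.
\]
By translation invariance, $L\bU'=0$. Superscripts will denote components. The components of $D_Uf_1(\bU)W$ are
\[
q_1=waW^{(1)}+HW^{(2)},\qquad q_2=(w^2+H)aW^{(1)}+2W^{(2)},\qquad q_3=W^{(3)},
\]
and the jump part of $\cL(V,\psi)$ is
\begin{equation}\label{jump}
\big(\,[q_1]-[H]\partial_t\psi,\ \ [q_2]+(g_+-g_-)\psi,\ \ [q_3]-H_*[H]\partial_y\psi\,\big).
\end{equation}
Here $H_*=\frac12(H_++H_-)$, and $g_+<0<g_-$ are the values of $g^{(2)}(\bU)=(H-w^2)H'$ at $0$ and $X$. In reference to the symmetry $(y,v)\mapsto(-y,-v)$, we call third components \emph{odd} and the first two \emph{even}.

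A Lax shock of isentropic gas dynamics is uniformly stable when $\mathrm{Ma}_+^2(H_+/H_--1)<1$, where $\mathrm{Ma}_+$ is the Mach number behind it \cite{Ma}. Here this quantity equals $(H_+^2-H_-^2)/(2H_+^2)<\frac12$. Thus the theory of \cite{Ma,Me} and \cite[Chapter~12]{BS} applies. For $N\ge6$ and $i\in\mathbb N$, let $e_i$ be the sum of the space-time $H^N$ norms, over $i<t<i+1$, of $Z$ and of the traces of $V$ at $x=0,X$. We use that theory in the following form.

\begin{prop}[Majda, M\'etivier]\label{p:local}
There are positive $\epsilon_*$, $C_0$, $\gamma_0$ such that the following hold.
\begin{enumerate}
\item Smooth, compactly supported, compatible data with $\cE_0\le\epsilon_*$ generate a unique smooth solution of \eqref{NL} on $[0,1]$, with $e_0\le C_0\cE_0$. Supports propagate at finite speed.
\item If this solution exists on $[0,i+1]$ and $e_i\le\epsilon_*$, then it extends smoothly to $[0,i+2]$, and $e_{i+1}\le C_0e_i$.
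\item If $\Re\lambda\ge\gamma_0$, then for functions of the form $e^{\lambda t+\mbi j\xi+\mbi\eta y}(V(x),\psi)$ the $L^2(I)\times\C^3$ norm of $\cL(V,\psi)$ controls, uniformly, $\|V\|_{L^2(I)}+|V(0)|+|V(X)|+|\psi|$.
\end{enumerate}
\end{prop}

The first two points are the existence and continuation theorems, together with the $H^N$ estimate behind them, written for the difference with $\bU$. The third is the maximal $L^2$ estimate. The references treat one shock and no source. Finite speed of propagation reduces our setting to one shock or none, and zeroth-order terms are absorbed by the large exponential weight in the maximal estimate.

\subsection{The sonic point}

Let $\widehat L=\lambda+\A\partial_x+\mbi\eta\B+\E$, let $\widehat\cL(\lambda,\xi,\eta)$ be the action of $\cL$ on normal modes, and set
\[
\mathcal X=\{W\in H^1(I)\,;\,\A W'\in H^1(I)\},\qquad \mathcal H=H^1(I)\times\C^3 .
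\]
The kernel of $\A(x_s)$ is spanned by $\mathbf e_s=(1,-1,0)/\sqrt2$, which is parallel to $\bU'(x_s)$. Since $L\bU'=0$,
\begin{equation}\label{sonic}
\langle\E(x_s)\mathbf e_s,\mathbf e_s\rangle=0,\qquad \langle\B\mathbf e_s,\mathbf e_s\rangle=0,\qquad\langle\A'(x_s)\mathbf e_s,\mathbf e_s\rangle=\kappa .
\end{equation}

\begin{lem}\label{l:fred}
Smooth functions are dense in $\mathcal X$. If $\Re\lambda>-\kappa/2$, then $\widehat L:\mathcal X\to H^1(I)$ is Fredholm of index $2$, and hence $\widehat\cL:\mathcal X\times\C\to\mathcal H$ is Fredholm of index $0$.
\end{lem}

\begin{proof}
The eigenvectors of $\A$ are constant. Split $W$ into its component $W_s$ along $\mathbf e_s$ and the orthogonal part $W_\flat$, and split $f=\widehat LW$ likewise. Put $\phi=(w-a)W_s'$ and $z=x-x_s$. By Hardy's inequality, $\mathcal X$ consists of the continuous $W$ with $W_\flat\in H^2$, $\phi\in H^1$ and $\phi|_{z=0}=0$. This gives the density. Differentiating the equation for $W_s$ and using \eqref{sonic}, we get
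\[
W_\flat'=O(f_\flat)+O(W),\qquad \phi'+\frac{\lambda}{\kappa z}\phi=f_s'+O(f_\flat)+O(\phi)+O(W).
\]
For $f_*\in L^2$, the only $H^1$ solution of $\phi'+\lambda\phi/(\kappa z)=f_*$ that vanishes at $0$ is given by $\phi(z)/z=\int_0^1\varsigma^{\lambda/\kappa}f_*(\varsigma z)\,\md\varsigma$. The latter is $L^2$-bounded because $\Re\lambda/\kappa>-1/2$. A contraction argument near $z=0$, followed by regular ODE theory, shows that $W\mapsto(f_s',f_\flat,W(x_s))$ is an isomorphism onto $L^2\times H^1\times\C^3$. Adding the scalar $f_s(x_s)$ and dropping $W(x_s)$ gives the index $3-1$.
\end{proof}

We now compute the kernel of $\widehat L$ for $\lambda=\eta=0$. The odd equation is $q_3'=-(c-w)q_3$. The mass equation says that $q_1$ is constant. With $\dot h=aW^{(1)}$, the momentum equation is
\[
\big((H-w^2)\dot h+2wq_1\big)'=g_h\,\dot h-2w(c-w)q_1
\]
for some smooth coefficient $g_h$, and $(\dot h,q_1)=(H',0)$ solves it. So the terms in $\dot h$ cancel at $x_s$, which leaves $(w'(x_s)+F)q_1=0$. Thus $q_1=0$, and then $\dot h/H'$ is constant. The kernel is therefore spanned by $\bU'$ and by one odd solution of strictly decreasing modulus. By Lemma~\ref{l:fred}, for small $(\lambda,\eta)$ the operator $\widehat L$ is onto and its kernel has an analytic basis of two elements. Together with $\psi$, this gives the basis used to define $\mathcal D$.

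\subsection{Wave trains}

Extend $H$ slightly beyond $I$ by \eqref{profile}. For small $s$ and $\mu=1-s/c$, the formulas $h=\mu^2H(z/\mu^2)$, $u=s+\mu w(z/\mu^2)$, $v=0$ define a profile $\bU^s(z)$ traveling at speed $s$, with $h(u-s)=\mu^3$. A shock of speed $s$ joins $\bU^s(X+\ell+z)$ on the left to $\bU^s(z)$ on the right if $h(u-s)^2+h^2/2$ takes the same value at both states. Since $g_+\ne g_-$, this determines $z=z(p)$ as a smooth function of $p=(\ell,s)$ near $0$, with $z(0)=0$ and $\partial_\ell z(0)=g_-/(g_+-g_-)\neq0$. For a small sequence $p=(p_j)$ define
\begin{gather*}
\cV(p)_j(x)=\bU^{s_j}\Big(x+z(p_j)+\frac xX\big(\ell_{j+1}+(\delta z(p))_j\big)\Big)-\bU(x),\\
\cZ(p)=\big(\cV(p),\ \ell_{\cdot+1}+\delta z(p),\ s,\ 0\big).
\end{gather*}

Write the left-hand side of \eqref{NL} as
\begin{equation}\label{split}
\partial_tP_0(Z)+\partial_yP_2(Z)+\cS(Z),\qquad P_i=(Jf_i(U),0),\quad\cS=(\partial_x\mathfrak f-Jg(U),[\mathfrak f]),
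\end{equation}
where the four entries of $Z$ are regarded as independent arguments. By construction, $\cS(\cZ(p))_j$ is a smooth function of $(p_{j-1},p_j,p_{j+1})$, and
\begin{equation}\label{train}
\cS(\cZ(p))_j=0\qquad\text{whenever }s_{j-1}=s_j=s_{j+1}.
\end{equation}
These are the exact trains: the speed is common to all shocks, but the spacings are arbitrary.

The even part of $\cV(p)_j(0)$ depends only on $p_j$, and does so through a local diffeomorphism of $\R^2$. Indeed, at $p_j=0$, $\partial_\ell$ changes $h$ but not $hu$, whereas $\partial_s(hu)=H_+-3/c>0$. Let $\cV_1$, $\cZ_1$, $z_1$ be the linearizations of $\cV$, $\cZ$, $z$ at $0$. To any pair $(V,\psi)$ we attach the following quantities, which depend on it \emph{linearly}. The sequence $p=(\ell,s)$ is defined by $(\cV_1p)_j(0)=V_j^{\rm even}(0)$, the phase is $\varphi=\psi-z_1p$, and
\begin{equation}\label{obs}
\Xi=(V^{(3)},\partial_y\psi),\qquad
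Y=\big(V^{\rm even}-\cV_1p,\ \ell_{\cdot+1}-\delta\varphi,\ s-\partial_t\varphi,\ \delta s,\ \partial_tZ,\ \partial_y\Xi\big).
\end{equation}
Finally, the mass of a source $\cN=(\cN^{\rm int},\cN^{\rm jump})$ is the sequence
\[
\mathfrak m(\cN)=\int_I\cN^{{\rm int},(1)}\,\md x+\cN^{{\rm jump},(1)} .
\]
For instance,
\begin{equation}\label{mass}
\mathfrak m(\cS(Z))_j=\mathfrak f^{(1)}_j(X)-\mathfrak f^{(1)}_{j-1}(X).
\end{equation}

\subsection{Low frequencies}

Throughout, $r=|\xi|+|\eta|$.

\begin{lem}\label{l:lf}
For small $(\lambda,\eta)$ and all $\xi$, there are a scalar $\Delta$, a vector $\Phi\in\mathcal X\times\C$, a linear form $\mathcal M$ on $\mathcal H$ and a bounded operator $\mathcal R_0$, all analytic in $(\lambda,\xi,\eta)$, such that $\Delta$ is even in $\eta$, equals $\mathcal D$ up to a non-vanishing factor, and
\[
\widehat\cL^{-1}=\mathcal R_0+\Delta^{-1}\,\Phi\,\mathcal M\qquad\text{when }\Delta\ne0 .
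\]
Moreover,
\begin{gather}
\|Z(\Phi)\|\lesssim|\lambda|+r,\qquad\|\Xi(\Phi)\|\lesssim|\eta|,\qquad
\|Y(\Phi)\|+|\Delta|\lesssim|\lambda|(|\lambda|+r)+\eta^2,\label{Phi}\\
|\mathcal M\cN|\lesssim|\mathfrak m(\cN)|+(|\lambda|+r)\|\cN\|_{\mathcal H},\qquad
|\mathcal M\cN|\lesssim|\eta|\,\|\cN\|_{\mathcal H}\ \text{ if $\cN$ is odd}.\label{Mform}
\end{gather}
\end{lem}

\begin{proof}
Let $\mathcal G$ be obtained from $\widehat\cL$ by replacing the first jump condition with the functional $\varphi$. It has index $0$. For $\eta=0$, consider
\[
\Phi_{\rm app}=(\cV_1p,\,1+z_1p),\qquad p=(1-e^{-\mbi\xi},\lambda).
\]
It has $\varphi=1$ and $Z(\Phi_{\rm app})=\cZ_1p+(0,0,\lambda z_1p,0)$. By \eqref{train}, $D\cS(0)\cZ_1p=O(|\lambda||\xi|)$. Hence
\begin{equation}\label{app}
\widehat\cL\,\Phi_{\rm app}=O\big(|\lambda|(|\lambda|+|\xi|)\big).
\end{equation}

Take $\lambda=\eta=0$ and a solution of the homogeneous problem without its first jump condition. The third jump condition gives $|q_3(0)|=|q_3(X)|$, so $q_3=0$ and $W\in\C\bU'$. The second then determines $\psi$. The solution is thus a multiple of $\Phi_{\rm app}$, and it vanishes if $\varphi=0$. Therefore $\mathcal G$ is invertible for all $\xi$ and small $(\lambda,\eta)$.

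Let $\Phi$ solve the $\mathcal G$-problem with zero source and $\varphi=1$. Let $\mathcal R_0\cN$ solve it with source $\cN$, deprived of its first jump component, and $\varphi=0$. Put
\[
\Delta=\mathfrak m(\widehat\cL\Phi),\qquad \mathcal M\cN=\mathfrak m(\cN-\widehat\cL\mathcal R_0\cN).
\]
The formula for $\widehat\cL^{-1}$ follows, and Cramer's rule relates $\Delta$ to $\mathcal D$. By \eqref{split} and \eqref{mass}, $\mathfrak m\circ\widehat\cL=O(|\lambda|+r)$. Even and odd components decouple at $\eta=0$. These two facts give \eqref{Mform}.

At the origin $\Phi=(0,1)$, which gives the bound on $Z(\Phi)$. By symmetry, $\Xi(\Phi)$ is odd in $\eta$, while $\Delta$ and the first four entries of $Y(\Phi)$ are even. The bounds on $\Xi$ and on the last two entries of $Y$ follow, and the remaining ones need only be checked at $\eta=0$. There \eqref{app} gives $\Phi-\Phi_{\rm app}=O(|\lambda|(|\lambda|+|\xi|))$ and the bound on $\Delta$. On $\Phi_{\rm app}$, the first three entries of $Y$ vanish and the fourth is $O(|\lambda||\xi|)$.
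\end{proof}

\section{High-frequency analysis}\label{s:hf}

\subsection{The index}\label{s:index}

Let $(\tau,k,\eta)$ be dual to $(t,x,y)$, and put $\zeta=(\tau,\eta)$. The eigenvalues $\Lambda$ of $k\A+\eta\B$ are $wk$ and $wk\pm a\sqrt{k^2+\eta^2}$. The characteristic set consists of the three disjoint sheets $\tau+\Lambda=0$. On it, a dot denotes the derivative along the rays $\dot x=\partial_k\Lambda$, $\dot k=-\partial_x\Lambda$, $\dot\zeta=0$. If $\mathbf e$ is a real unit eigenvector, then $\dot x=\langle\A\mathbf e,\mathbf e\rangle$, and we set
\[
\beta=\langle(\tfrac12\A'-\E)\mathbf e,\mathbf e\rangle .
\]
Put
\[
\Omega=\tau+wk,\qquad\Sigma=(w^2-H)k+w\tau,\qquad d(x)=\tau^2+(w^2-H)\eta^2 .
\]
The vortical sheet is $\Omega=0$. On the acoustic sheets,
\begin{equation}\label{ac}
\Omega^2=H(k^2+\eta^2),\qquad\Omega\,\dot x=\Sigma,\qquad\Sigma^2=Hd .
\end{equation}
For $\zeta\neq0$ one has $d(X)>0$, and $d'>0$ if $\eta\ne0$. We call $\zeta$ \emph{hyperbolic}, \emph{glancing} or \emph{elliptic} according as $d(0)$ is positive, zero or negative.

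Let $S$ be the square root of $Hd$ that has the sign of $\tau$ if $d\ge0$ (positive if $\tau=0$), and negative imaginary part if $d<0$. Two eigenpairs of $\cK=-\A^{-1}(\tau+\eta\B)$ are
\[
k_a=\frac{S-w\tau}{w^2-H}=\frac{H\eta^2-\tau^2}{S+w\tau},\quad R_a=\Big(-\frac{\tau+wk_a}{a},k_a,\eta\Big);\qquad
k_v=-\frac\tau w,\quad R_v=(0,w\eta,\tau).
\]
The vortical ray $k=k_v(x)$ always crosses $I$, with $\dot x=w>0$. When $\zeta$ is hyperbolic the acoustic ray $k=k_a(x)$ does too, because $\dot x$ does not vanish on it and is positive where $w>a$. For these rays we define the travel time $t_i$ and the gain $\Gamma_i>0$ by
\begin{equation}\label{gain}
t_i=\int_0^X\frac{\md x}{\dot x},\qquad
\Gamma_i^2=\frac{\langle\A R_i,R_i\rangle(0)}{\langle\A R_i,R_i\rangle(X)}\exp\int_0^X\frac{2\beta}{\dot x}\,\md x,\qquad i\in\{a,v\}.
\end{equation}
If $\zeta$ is not hyperbolic we set $\Gamma_a=0$ and $t_a=t_v$.

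The gains are explicit. On the acoustic ray, put $\mathsf n=-ak/\Omega$. Then $\dot x=w+a\mathsf n$, $\langle\A R_a,R_a\rangle=2S\Omega/H$, and $\dot\Omega/\Omega=wa'/a-w'\mathsf n^2$. Inserting $\sqrt2\,\mathbf e=(1,\mathsf n,-a\eta/\Omega)$ in $\beta$ gives
\[
2\beta=\Big(\log\frac{|\Omega|}{H}\Big)^{\displaystyle\cdot}-\frac{c-w}{H}\Big(1+\mathsf n^2+\frac{c-w}a\,\mathsf n\Big).
\]
With the analogous computation for $\mathbf e=R_v/|R_v|$, we find
\begin{equation}\label{explicit}
\begin{aligned}
\Gamma_a&=\sqrt{\frac{S(0)}{S(X)}}\,\exp\Big(-\int_0^X\frac{c-w}{2H}\Big(1+\mathsf n^2+\frac{c-w}a\,\mathsf n\Big)\frac{\md x}{w+a\mathsf n}\Big),\\
\Gamma_v&=\frac{\tau^2+w(0)^2\eta^2}{\tau^2+w(X)^2\eta^2}\,\exp\Big(-\int_0^X(c-w)\,\frac{\tau^2+2w^2\eta^2}{\tau^2+w^2\eta^2}\,\md x\Big).
\end{aligned}
\end{equation}

We turn to the shock. Eliminating $\psi$ from the principal part of \eqref{jump} leads to the boundary operator
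\[
\mathfrak BW=\big(\partial_t[q_2],\ \partial_y[q_2],\ \partial_t[q_3]-H_*\partial_y[q_1]\big).
\]
The values of $(q_2,\ \tau q_3-H_*\eta q_1)$ on $R_a$ and $R_v$ are the columns of
\[
M(x)=\begin{pmatrix}-(wS+H\tau)&2w\eta\\ \eta(\tau+H_*S)&\tau^2-H_*\eta^2\end{pmatrix},
\]
and
\[
-\det M=wS(\tau^2+H_*\eta^2)+\tau\big(Hd+(w+H(H-H_*))\eta^2\big).
\]
The matrix $M(0)$ is invertible. Indeed, if $\zeta$ is elliptic, its determinant is not real. Otherwise $\tau\neq0$, the second term is nonzero with the sign of $\tau$, and the first is zero or has that sign. For real $\gamma$ and $|\zeta|=1$ define
\[
G_\gamma(\zeta)=\diag\big(\Gamma_ae^{-\gamma t_a},\Gamma_ve^{-\gamma t_v}\big)\,M(0)^{-1}M(X).
\]
The \emph{high-frequency index} $\cI_\gamma(\zeta)$ is the larger of the spectral radii of $\diag(\pm1,1)\,G_\gamma(\zeta)$. The next lemma is an elementary case of \cite[Lemma~2.1]{RZ}.

\begin{lem}\label{l:alg}
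$\cI_\gamma(\zeta)=\inf\|\Theta G_\gamma(\zeta)\Theta^{-1}\|$, where the infimum is over positive diagonal matrices $\Theta$.
\end{lem}

\begin{proof}
The inequality $\le$ is clear. If $G_\gamma$ is triangular, its off-diagonal entry can be scaled to be arbitrarily small. Otherwise $\zeta$ is hyperbolic and $G_\gamma$ is real. Then one of $\diag(\pm1,1)G_\gamma$ has off-diagonal entries of the same sign, and some $\Theta$ makes it symmetric.
\end{proof}

\subsection{Propagation through one cell}

In this subsection functions depend on $(j,t,x,y)\in\Z\times\R\times I\times\R$, and are smooth and compactly supported. We write $\|\cdot\|_{H^m}$ for space-time norms, and $\tn W_m$ for the sum of the $H^m$ norms of $W$ and of its traces at $x=0,X$. An \emph{$\epsilon$-perturbation} of $L$ is an operator
\[
L'=\begin{pmatrix}\cT_0&\cT_1&\cT_2\\\cT_1&\cT_0&0\\\cT_2&0&\cT_0\end{pmatrix}+\E,
\]
where $\cT_0,\cT_1,\cT_2$ are smooth real vector fields whose coefficients are $\epsilon$-close in $W^{2,\infty}$ to those of $\partial_t+w\partial_x$, $a\partial_x$, $a\partial_y$.

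We use the defect measures of \cite{Ge,Ta}. If $u_n$ is bounded in $L^2$ and tends to $0$ in $H^{-1}$, then along a subsequence
\[
\langle b(x,D)u_n,u_n\rangle\longrightarrow\int\tr(b\,\md\boldsymbol\mu)
\]
for all symbols $b$ homogeneous of degree $0$ at infinity, where $\boldsymbol\mu$ is a nonnegative Hermitian measure. Our symbols never depend on $(j,t,y)$. So $\boldsymbol\mu$ lives on a compact set, and its total mass is $\lim\|u_n\|^2$. We say that such a measure is polarized in a subspace if its density has range in that subspace.

\begin{lem}\label{l:prop}
Let $L_n$ be $\epsilon_n$-perturbations of $L$ with $\epsilon_n\to0$, and let $\gamma_n\to\gamma>-\kappa/2$. Assume
\[
\tn{W_n}_1\le1,\qquad\tn{W_n}_0\to0,\qquad\|(L_n+\gamma_n)W_n\|_{H^1}\to0 .
\]
Let $\nu^0$, $\nu^X$ be defect measures, on $|\zeta|=1$, of the traces of $|D_{t,y}|W_n$. Then both are polarized in $\mathrm{span}(R_a,R_v)$, and in this basis
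\begin{equation}\label{transfer}
\nu^X_{ii}=\Gamma_i^2e^{-2\gamma t_i}\,\nu^0_{ii},\qquad i\in\{a,v\}.
\end{equation}
If $\nu^0=0$, then $\tn{W_n}_1\to0$ along a subsequence.
\end{lem}

\begin{proof}
\emph{Step 1: the interior measure.} Extend $\nabla_{t,x,y}W_n$ by zero outside $I$. The extension and its curl tend to $0$ in $H^{-1}$, because $W_n\to0$ in $L^2$ and its traces tend to $0$ in $H^{1/2}$. So its defect measure has the form $\omega\otimes\omega\otimes\boldsymbol\mu$, where $\omega=(\tau,k,\eta)\in\mathbb S^2$ and $x\in I$. The equation gives $(\tau+k\A+\eta\B)\boldsymbol\mu=0$. Hence $\boldsymbol\mu=\mathbf e\otimes\mathbf e\,\mu$, with $\mu$ a scalar measure on the characteristic set. At $x=0,X$ the equation also gives $\partial_xW_n=\mbi\cK(x,D)W_n+o(1)$ in $L^2$.

\emph{Step 2: transport.} Let $b(x,\omega)$ be real and homogeneous of degree $2$. Assume that either $b$ is smooth and vanishes near $x=0,X$, or $b$ vanishes near $x=x_s$ and is a polynomial of degree at most $2$ in $k$ with coefficients smooth for $\zeta\ne0$. Then
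\begin{equation}\label{transport}
\int\big(\dot b+2(\beta-\gamma)b\big)\,\md\mu=\int\tr\big(\A\,b|_{x=X,k=\cK}\,\md\nu^X\big)-\int\tr\big(\A\,b|_{x=0,k=\cK}\,\md\nu^0\big).
\end{equation}
To see this, it suffices to take $b=\chi(x)^2b_0\,\omega_l\omega_{l'}$, with $b_0$ a scalar multiplier of order $0$ that depends only on $\zeta$ in the second case. Write Green's formula for the symmetric system $L_n+\gamma_n$ and the pair $\chi b_0(D)\chi\partial_lW_n$, $\partial_{l'}W_n$. By Calder\'on's commutator estimate, the terms that involve $L_n-L$ are $O(\epsilon_n)$. In the second case one uses here that $\A$ is invertible on the support of $\chi$, so that $\partial_x\nabla W_n$ is bounded there in $L^2_xH^{-1}_{t,y}$. By the symbolic calculus, the remaining interior terms converge to the integral against $\boldsymbol\mu$ of
\[
\A\,\partial_xb-(k\A'+\eta\B')\,\partial_kb+(\A'-\E-\E^T-2\gamma)\,b ,
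\]
which is the left-hand side of \eqref{transport}. The boundary terms give the right-hand side, since $\A\cK$ is symmetric.

\emph{Step 3: the sonic line.} The only characteristic points with $\zeta=0$ lie over $x_s$. Near them, $\dot k=-(\kappa+o(1))k$, and $2\beta=\kappa+o(1)$ by \eqref{sonic}. Take $b=k^2\chi(|\zeta|^2/k^2)$, where $\chi\geq0$ is nonincreasing, equals $1$ near $0$, and has small support. On the characteristic set, $b$ is supported near $x_s$, so we may cut it off in $x$ at no cost. We have
\[
\dot b+2(\beta-\gamma)b\le-(\kappa+2\gamma-o(1))\,b .
\]
By \eqref{transport}, $\mu$ vanishes near these points. Thus $|k|\le C|\zeta|$ on the support of $\mu$.

By homogeneity we now normalize $|\zeta|=1$. Since $b$ may be multiplied by any function of $\zeta$, we can disintegrate $\mu$, $\nu^0$, $\nu^X$ with respect to a common measure on the circle, and \eqref{transport} holds in almost every fiber. We fix such a $\zeta$ and keep the same notation.

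\emph{Step 4: the rays.} At a point where $\dot x=0$, we have $d=0$ and $\eta\ne0$, and differentiating \eqref{ac} gives
\begin{equation}\label{convex}
\Omega\dot\Sigma=\tfrac12Hd'>0 .
\end{equation}
So the ray field has no zero. Hence, over $0<x<X$, $\mu$ has on each ray a density $\rho$ with respect to time, and $\dot\rho=2(\beta-\gamma)\rho$. By Step 3, $\rho\equiv0$ on every ray along which $k$ is unbounded.

The acoustic set consists of the graphs $k=(\pm S-w\tau)/(w^2-H)$ over $\{d\ge0\}$. If $\tau=0$, both blow up at $x_s$. If $\tau\ne0$, the graph with the minus sign blows up on each side of $x_s$. If moreover $\zeta$ is elliptic, the graph of $k_a$ joins it at the zero of $d$, so they lie on the same ray. Therefore only two rays can carry mass: $k=k_v(x)$ and, when $d(0)\ge0$, $k=k_a(x)$.

\emph{Step 5: the endpoints.} Let $P(k)$ be a polynomial of degree at most $2$, and let $\chi$ be a cutoff equal to $1$ near $0$. Take $b=x\chi(x/\epsilon)P(k)$ and let $\epsilon\to0$. This gives $\int_{x=0}\dot xP\,\md\mu=0$. There are at most three characteristic points over $x=0$, so $\mu$ charges none of them, except possibly the point $(0,k_a)$ when $\zeta$ is glancing. Call its mass $\mu_g$, with $\mu_g=0$ in the other cases. Likewise, there is no mass over $x=X$. Now $b=\chi(x/\epsilon)P(k)$, and its analogue at $X$, give
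\begin{equation}\label{ends}
\begin{aligned}
\tr(\A P(\cK)\nu^0)&=\sum_iP(k_i(0))\rho_i(0)-\mu_g\big(\dot P+2(\beta-\gamma)P\big)(0,k_a),\\
\tr(\A P(\cK)\nu^X)&=\sum_iP(k_i(X))\rho_i(X),
\end{aligned}
\end{equation}
where the sums run over the rays that may carry mass.

At $x=X$, and at $x=0$ for hyperbolic $\zeta$, the matrix $\cK$ has three distinct real eigenvalues. Its eigenvectors $R$ are $\A$-orthogonal and satisfy $\langle\A R,R\rangle=\dot x|R|^2\ne0$. Taking Lagrange polynomials in \eqref{ends} gives
\begin{equation}\label{flux}
\langle\A R_i,R_i\rangle\,\nu_{ii}=\rho_i
\end{equation}
on those rays, and shows that the other diagonal entries of $\nu$ vanish. The polarization follows by positivity.

Let $\zeta$ be glancing, and take $P=\Omega\Sigma|_{x=0}$, whose roots are $k_v(0)$ and $k_a(0)$. For small $x>0$, the form $\A\,(\Omega\Sigma)(\cK)$ is diagonal in the eigenbasis, with entries $0$ and $\Sigma^2|R|^2$ by \eqref{ac}. By continuity, $\A P(\cK)\ge0$ at $x=0$. On the other hand, \eqref{ends} reads
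\[
\tr(\A P(\cK)\nu^0)=-\mu_g\,\Omega\dot\Sigma .
\]
By \eqref{convex}, both sides vanish. So $\mu_g=0$, and $\nu^0$ is polarized in $\ker P(\cK)=\mathrm{span}(R_a,R_v)$. Taking $P=\Omega$ and $P=\Sigma$ then gives \eqref{flux} again. Since $\langle\A R_a,R_a\rangle=0$ at $x=0$, we get $\rho_a\equiv0$.

If $\zeta$ is elliptic, $P=\Omega^2-H(k^2+\eta^2)$ gives \eqref{flux} for $i=v$, in the eigenbasis $(R_a,\overline{R_a},R_v)$. In all cases, \eqref{flux} and Step 4 yield \eqref{transfer}. They also show that $\nu^0=0$ forces $\mu=0$ and $\nu^X=0$, which is the last assertion.

\emph{Step 6: polarization in the elliptic region.} It remains to exclude $\overline{R_a}$ at $x=0$. Apply $\cT_0$, $-\cT_1$, $-\cT_2$ to the three equations and add. This shows that $(\cT_0^2-\cT_1^2-\cT_2^2)W_n^{(1)}$ is bounded in $L^2$. Let $b_0(\zeta)$ be a multiplier of order $0$, supported in $|\zeta|\geq1$ and in a closed subcone of the elliptic region. With $\mathsf k=k_a(0,D)$, set
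\[
\phi_n=\chi(x/\epsilon)\,b_0(D)W_n^{(1)},\qquad\phi_n^+=(\partial_x-\mbi\bar{\mathsf k})\phi_n,\qquad\phi_n^-=(\partial_x-\mbi\mathsf k)\phi_n,
\]
and $Q_n=\|(\phi_n^+,\phi_n^-)\|_{L^2_xH^{1/2}_{t,y}}$. On the support of $b_0$ we have $\Im k_a\gtrsim|\zeta|$, so $Q_n$ controls $\nabla\phi_n$ in the same space. Divide the wave equation by the coefficient of $\partial_x^2$, and replace the other coefficients by their unperturbed values at $x=0$. We obtain
\[
(\partial_x-\mbi\mathsf k)\phi_n^+=(\partial_x-\mbi\bar{\mathsf k})\phi_n^-=f_n+\tilde f_n,
\]
where $f_n$ is bounded in $L^2$ for fixed $\epsilon$, and $\|\tilde f_n\|_{L^2_xH^{-1/2}_{t,y}}\lesssim(\epsilon+\epsilon_n)Q_n$. For small $\epsilon$, the support of $\chi(x/\epsilon)b_0$ meets only the vortical sheet, where $\mathbf e^{(1)}=0$. Hence $\phi_n^\pm\to0$ in $L^2$. Pairing the two equations with $\phi_n^+$ and $\phi_n^-$ therefore gives
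\[
Q_n^2\lesssim\|\phi_n^+|_{x=0}\|^2+(\epsilon+\epsilon_n)Q_n^2+o(1),\qquad
\|\phi_n^-|_{x=0}\|^2\lesssim(\epsilon+\epsilon_n)Q_n^2+o(1).
\]
The traces are bounded and do not depend on $\epsilon$. So $\phi_n^-|_{x=0}\to0$. This means that $\nu^0$ is polarized in the kernel of $R\mapsto((\cK-k_a)R)^{(1)}$, which is $\mathrm{span}(R_a,R_v)$.
\end{proof}

Lemma~\ref{l:prop} and Proposition~\ref{p:hf} below also apply to single modes $e^{\mbi(\tau t+j\xi+\eta y)}W(x)$ with $W\in\mathcal X$. One approximates $W$ by smooth functions, multiplies by cutoffs in $(j,t,y)$ of growing width, and normalizes. For $|\zeta|\geq1$, the norm $\tn W_1$ is then equivalent to
\[
\|W'\|_{L^2}+|\zeta|\big(\|W\|_{L^2}+|W(0)|+|W(X)|\big).
\]

\subsection{From the spectrum to a robust estimate}

\begin{prop}\label{p:nec}
Let $\gamma>-\kappa/2$, and let $\zeta$ be a non-glancing unit vector. Assume that $\diag(\iota,1)G_\gamma(\zeta)$ has spectral radius larger than $1$ for some $\iota\in\{\pm1\}$. Let $\zeta_n=(\tau_n,\eta_n)\to\infty$ with $\zeta_n/|\zeta_n|\to\zeta$. If $\zeta$ is hyperbolic, assume also that
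\begin{equation}\label{phase}
\exp\Big(\mbi\int_0^X(k_a-k_v)(x,\zeta_n)\,\md x\Big)\longrightarrow\iota .
\end{equation}
Then for large $n$ there is an eigenvalue at some $(\xi,\eta_n)$ with $\Im\lambda=\tau_n$ and $\Re\lambda>\gamma$.
\end{prop}

\begin{proof}
Choose $\gamma''>\gamma$ with $\|G_{\gamma''}(\zeta)\|<1$. For $\gamma'\in[\gamma,\gamma'']$, let $K_n(\gamma')$ be the kernel of $\widehat L$ at $(\gamma'+\mbi\tau_n,\eta_n)$. For $W$ in it, let $\mathsf c(0),\mathsf c(X)\in\C^2$ be the coordinates of its traces along $R_a,R_v$ in the eigenbasis of $\cK$ at $\zeta$. Apply Lemma~\ref{l:prop} to arbitrary normalized sequences of such $W$. We find that, for large $n$ and uniformly in $\gamma'$,
\[
\|W\|_{L^2}+|W(0)|+|W(X)|\lesssim|\mathsf c(0)|,
\]
and that the third coordinates of the traces are $o(|\mathsf c(0)|)$. If $\zeta$ is elliptic, so is $\mathsf c_a(X)$. With Lemma~\ref{l:fred}, it follows that $W\mapsto\mathsf c(0)$ is an isomorphism onto $\C^2$, that $\widehat L$ is onto, and that $K_n(\gamma')$ depends continuously on $\gamma'$.

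We next identify the phases. On a ray $k=k_i(x,\zeta_n)$ that crosses $I$, consider the function $\phi=e^{\mbi\int_0^xk_i}(\alpha\mathbf e+\phi_1)$, where $\mathbf e=R_i/|R_i|$ and $\alpha>0$ solves
\[
\dot x\,\alpha'+\Big(\frac12\frac{\md\dot x}{\md x}+\beta-\gamma'\Big)\alpha=0,\qquad\alpha(0)=1 .
\]
This equation says that $(\A\alpha\mathbf e)'-\alpha(\E^T+\gamma')\mathbf e$ is orthogonal to $\mathbf e$, and so lies in the range of $\tau_n+k_i\A+\eta_n\B$. We may thus choose $\phi_1=O(|\zeta_n|^{-1})$ in $C^1$ so that the formal adjoint satisfies $\widehat L^*\phi=O(|\zeta_n|^{-1})$. Then the values of $\langle\A W,\phi\rangle$ at $0$ and $X$ differ by $o(|\mathsf c(0)|)$, that is,
\[
\mathsf c_i(X)=\Gamma_ie^{-\gamma't_i}e^{\mbi\int_0^Xk_i}\,\mathsf c_i(0)+o(|\mathsf c(0)|).
\]

Since $M(0)$ is invertible, for large $n$ each $W\in K_n(\gamma')$ determines a unique $(W^+,\psi)\in K_n(\gamma')\times\C$ such that \eqref{jump} vanishes with left trace $W(X)$ and right trace $W^+(0)$. Moreover, $\mathsf c^+(0)=M(0)^{-1}M(X)\mathsf c(X)+o(|\mathsf c(0)|)$. The spectral radius of $W\mapsto W^+$ is continuous in $\gamma'$, and it converges to that of $\diag(\iota,1)G_{\gamma'}(\zeta)$. So it equals $1$ for some $\gamma'\in(\gamma,\gamma'')$. An eigenvector with eigenvalue $e^{\mbi\xi}$ is the required normal mode.
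\end{proof}

\begin{cor}\label{c:index}
Under {\rm(D1)}, $\cI_\gamma(\zeta)<1$ for all $\gamma>-\theta$ and all $\zeta$.
\end{cor}

\begin{proof}
For hyperbolic $\zeta$, the function $k_a-k_v$ does not vanish on $I$ and is homogeneous of degree $1$. So \eqref{phase} can be achieved along multiples of $\zeta$. By (D1) and Proposition~\ref{p:nec}, $\cI_{-\theta}(\zeta)\le1$ for non-glancing $\zeta$. On the closed elliptic region, $\cI_\gamma=|(G_\gamma)_{vv}|$ is continuous, so the bound holds at glancing points too. Finally, Lemma~\ref{l:alg} gives $\cI_\gamma\le e^{-(\gamma+\theta)\min(t_a,t_v)}\cI_{-\theta}$.
\end{proof}

\begin{prop}\label{p:hf}
Assume that $\cI_\gamma(\zeta)<1$ for all $\zeta$ and all $\gamma$ in a compact subset of $(-\kappa/2,\infty)$. There are positive $\epsilon$, $C$ such that, for these $\gamma$ and every $\epsilon$-perturbation $L'$ of $L$,
\begin{equation}\label{hf}
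\tn W_1\le C\big(\|(L'+\gamma)W\|_{H^1}+\|\mathfrak BW\|_{L^2}+\tn W_0\big).
\end{equation}
\end{prop}

\begin{proof}
Otherwise there is a sequence as in Lemma~\ref{l:prop} with $\tn{W_n}_1=1$ and $\mathfrak BW_n\to0$ in $L^2$. Defect measures are unchanged by the shift in $j$. So, in the bases $(R_a,R_v)$,
\[
M(0)\nu^0M(0)^*=M(X)\nu^XM(X)^* .
\]
By \eqref{transfer}, $\nu^X$ and $G_\gamma\nu^XG_\gamma^*$ have the same diagonal. In each fiber, choose $\Theta$ with $\|\Theta G_\gamma\Theta^{-1}\|<1$. Then
\[
\tr(\Theta\nu^X\Theta)=\tr(\Theta G_\gamma\nu^XG_\gamma^*\Theta)\le\|\Theta G_\gamma\Theta^{-1}\|^2\tr(\Theta\nu^X\Theta).
\]
Hence $\nu^X=0$ and $\nu^0=0$. By Lemma~\ref{l:prop}, this contradicts $\tn{W_n}_1=1$.
\end{proof}

\begin{cor}\label{c:res}
Under {\rm(D1)}, if $\Re\lambda\ge-\theta/2$ and $|\lambda|+|\eta|$ is large, then $\widehat\cL$ is invertible, and $(V,\psi)=\widehat\cL^{-1}\cN$ satisfies
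\[
\|V\|_{L^2}+|V(0)|+|V(X)|+|\psi|\lesssim\|\cN\|_{\mathcal H}.
\]
\end{cor}

\begin{proof}
By Lemma~\ref{l:fred}, an a priori bound suffices. By Proposition~\ref{p:local}, we may assume $\lambda=\gamma+\mbi\tau$ with $\gamma\le\gamma_0$. From \eqref{jump} we get $|\zeta||\psi|\lesssim\tn W_0+\|\cN\|_{\mathcal H}$ and $|\mathfrak BW|\lesssim|\zeta|(\|\cN\|_{\mathcal H}+|\psi|)$. Thus \eqref{hf} yields $|\zeta|\tn W_0\lesssim|\zeta|\|\cN\|_{\mathcal H}+\tn W_0$, and the last term is absorbed.
\end{proof}

\section{Linear stability}\label{s:lin}

From now on we assume (D1)--(D2) and write $\langle t\rangle=1+t$. Let $\|\phi(t)\|_m$ be the sum of the $L^2$ norms, at time $t$, of the derivatives of $\phi$ in $(t,x,y)$ of order at most $m$. For sources, $L^p$ stands for $L^p(\Z\times\R_y;\mathcal H)$.

\begin{prop}\label{p:lin}
There is $\alpha>0$ with the following property. Let $(V,\psi)$ be smooth for $t\le T$, compactly supported in $(j,y)$, and zero for $t\le0$. Assume that
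\[
\cL(V,\psi)=\cN=\cN_1+\cN_2+\cN_3,\qquad\mathfrak m(\cN_2)=\delta\varrho,\qquad\cN_3\text{ is odd}.
\]
Then each quantity in the table below is bounded at time $t\le T$ by a constant times
\begin{multline*}
\int_0^t\Big(e^{-\alpha(t-t')}\|\cN\|_9+\frac{\|\cN_1\|_{L^1}}{\langle t-t'\rangle^{\vartheta_1}}+\frac{\|(\cN_2,\varrho)\|_{L^1}}{\langle t-t'\rangle^{\vartheta_2}}\\
+\min\Big\{\frac{\|\cN_3\|_{L^1}}{\langle t-t'\rangle^{\vartheta_1+1/2}},\frac{\|\cN_3\|_{L^2}}{\langle t-t'\rangle^{\vartheta_3}}\Big\}\Big)\,\md t',
\end{multline*}
where the sources are evaluated at time $t'$, and $\sigma>0$ is arbitrary:
\[
\begin{array}{c|ccccc}
&\|Z\|_0&\|\Xi\|_0&\|\partial_yZ\|_0&\|Y\|_0&\|\psi\|_{L^\infty}\\\hline
\vartheta_1&1/4&1/2&3/4&1&1/2-\sigma\\
\vartheta_2&1/4&3/4&3/4&1&1/2-\sigma\\
\vartheta_3&0&0&1&1&0
\end{array}
\]
\end{prop}

\begin{proof}
\emph{Critical eigenvalues.} By Lemma~\ref{l:lf},
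\[
\Delta=\Delta_0\lambda^2+\mbi\Delta_1\lambda\xi+\Delta_2\eta^2+O\big((|\lambda|+r)^3\big).
\]
The $\Delta_i$ are real because the system is real, and nonzero by (D2). Condition (D1) at $\xi=0$ forces $\Delta_0\Delta_2>0$, so that $\Delta_1^2\xi^2+4\Delta_0\Delta_2\eta^2\approx r^2$. By the Weierstrass preparation theorem, there is $\xi_0>0$ such that, for $|\xi|,|\eta|\le\xi_0$, $\Delta$ has exactly two zeros $\lambda_1,\lambda_2$ in a fixed small disc. They satisfy $|\lambda_i|\lesssim r$, $|\lambda_1-\lambda_2|\approx r$ and $|\lambda_1\lambda_2|\lesssim\eta^2$. For $|\xi|\ge\xi_0$ and $|\eta|\le\eta_0$, with $\eta_0\le\xi_0$ small, (D2) gives exactly one zero in a smaller fixed disc. It is simple and $O(\eta^2)$. In both cases we may assume that the zeros lie in the concentric disc four times smaller.

For $|\eta|\le\eta_0$ we call these zeros critical. Each of them satisfies
\begin{equation}\label{crit}
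|\partial_\lambda\Delta(\lambda_i)|\gtrsim r,\qquad
|e^{\lambda_it}|\le e^{-\theta(|\lambda_i|^2+\eta^2)t},\qquad
\text{and either }|\lambda_i|\approx r\text{ or }|\lambda_i|\lesssim\eta^2/r .
\end{equation}
By (D1), all other eigenvalues satisfy $\Re\lambda\le-2\alpha$ for some $0<\alpha<\min(\theta,1)/2$.

\emph{Regular part.} Extend $(V,\psi)$ to a smooth function with compact support in time, and take its Laplace--Fourier transform. Let $\mathcal O$ be one of $Z,\Xi,\partial_yZ,Y,(\psi,\partial_y\psi)$. Its symbol has degree at most $2$ in $(\lambda,\eta)$. Subtract from $\mathcal O\widehat\cL^{-1}$ its polar parts at the critical zeros. The remainder is analytic in $\Re\lambda\ge-\alpha$, and it is bounded there by $C(1+|\lambda|+|\eta|)^2$.

Indeed, outside the discs this bound holds for $\mathcal O\widehat\cL^{-1}$ by compactness and Corollary~\ref{c:res}. It holds there for the sum of the polar parts, which is a Cauchy integral over the circle of half radius. It extends inside the discs by the maximum principle. After division by $(1+\lambda)^4(1+\eta^2)$, the remainder is thus the Laplace transform of a kernel that is supported in $t\ge0$ and is $O(e^{-\alpha t})$. By Plancherel's theorem, and by $H^1(\R)\subset L^\infty(\R)$ for $\psi$, this gives the first term of the bound.

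\emph{Polar part.} A critical zero contributes
\[
\int_0^te^{\lambda_i(t-t')}\,\frac{\mathcal O(\Phi)\,\mathcal M\widehat\cN(t',\xi,\eta)}{\partial_\lambda\Delta}\bigg|_{\lambda=\lambda_i}\,\md t' .
\]
By \eqref{Phi} and \eqref{crit}, the factor $\mathcal O(\Phi)/\partial_\lambda\Delta$ is bounded, for $Z$, $\Xi$, $\partial_yZ$, $Y$, $\psi$ respectively, by a constant times
\[
1,\qquad|\eta|/r,\qquad|\eta|,\qquad|\lambda_i|+\eta^2/r,\qquad1/r .
\]
Multiply these by $|e^{\lambda_it}|$, and use \eqref{crit} together with $\int r^{-2}\md\xi\lesssim|\eta|^{-1}$ and $\int r^{-1}\md\xi\lesssim\log(2+|\eta|^{-1})$. The first four products are $O(\langle t\rangle^{-\vartheta_1})$ in $L^2_{\xi,\eta}$, and the last one is so in $L^1_{\xi,\eta}$. Since $\|\widehat\cN\|_{L^\infty}\le\|\cN\|_{L^1}$, this handles $\cN_1$.

By \eqref{Mform}, $\cN_2$ gains a factor $r$, which improves the exponent of $\Xi$ to $3/4$. The source $\cN_3$ gains a factor $|\eta|$, and hence $\langle t\rangle^{-1/2}$. Finally, the $L^2$ bounds on $\cN_3$ follow from Plancherel's theorem. Indeed, after this gain all five multipliers are bounded and compactly supported, and $|\eta|(|\eta|+|\lambda_i|)|e^{\lambda_it}|\lesssim\langle t\rangle^{-1}$.
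\end{proof}

\section{Nonlinear stability}\label{s:nl}

\subsection{Normal form}

Let $(V,\psi)$ solve \eqref{NL} with $Z$ small. Define $p_j(t,y)$ by the nonlinear relation $\cV(p)_j(0)=V_j^{\rm even}(0)$, and set
\[
(V^\sharp,\psi^\sharp)=\big(\cV(p)-\cV_1p,\ z(p)-z_1p\big),\qquad
(\widetilde V,\widetilde\psi)=(V,\psi)-(V^\sharp,\psi^\sharp).
\]
The sequence attached linearly to $(\widetilde V,\widetilde\psi)$ in \eqref{obs} is this same $p$, and its phase is $\varphi=\psi-z(p)$. Let $\widetilde Z$, $\widetilde\Xi$, $\widetilde Y$ be the corresponding quantities, and put $\widetilde\Upsilon=(\widetilde\Xi,\partial_y\widetilde Z)$.

We write $\phi_1*\phi_2$ for a finite sum of products of three factors: a derivative of a component of $\phi_1$, a derivative of a component of $\phi_2$, and a smooth function of $x$ and of derivatives of $\widetilde Z$. All these derivatives have order at most $3$. They may be shifted in $j$ or evaluated at $x=0,X$.

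\begin{lem}\label{l:nf}
One has $\cL(\widetilde V,\widetilde\psi)=\cN_1+\cN_2+\cN_3$, where $\mathfrak m(\cN_2)=\delta\varrho$, $\cN_3$ is odd, and
\[
\cN_1=\widetilde Z*\widetilde Y+\widetilde\Xi*\partial_y\widetilde Z,\qquad
(\cN_2,\varrho)=\widetilde\Upsilon*\widetilde\Upsilon,\qquad
\cN_3=\widetilde Z*\widetilde\Upsilon .
\]
\end{lem}

\begin{proof}
Let $Q_0$, $Q_2$, $Q$ be the remainders of the first-order Taylor expansions at $0$ of $P_0$, $P_2$, $\cS$ in \eqref{split}. Then
\begin{equation}\label{nf}
-\cL(\widetilde V,\widetilde\psi)=\partial_tQ_0(Z)+\partial_yQ_2(Z)+Q(Z)+\cL(V^\sharp,\psi^\sharp).
\end{equation}
Recall that $(V^\sharp,\psi^\sharp)$ is quadratic in $p$, that $p$ is linear in a trace of $\widetilde V$, that $v=\widetilde V^{(3)}$, and that $\partial_y\psi=\partial_y\widetilde\psi+p*\partial_yp$.

Every term in the odd component of \eqref{nf} is at least quadratic and contains $v$, $\partial_y\psi$ or a $y$-derivative. This component gives $\cN_3$.

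Consider the even components. First, $\partial_tQ_0(Z)=\widetilde Z*\partial_t\widetilde Z$. Since $f_2^{\rm even}=vf_0^{\rm even}$,
\[
\partial_yQ_2(Z)=\widetilde Z*\partial_yv+v*\partial_y\widetilde Z,\qquad
\cL(V^\sharp,\psi^\sharp)=D\cS(0)\big(\cZ(p)-\cZ_1p\big)+p*\partial_tp .
\]
Let $Z^{\rm even}$ be $Z$ with $v$ and $\partial_y\psi$ replaced by $0$. The even part of $\cS$ depends on these two variables only through $v\Psi_y$ and $v^2$. Hence $Q(Z)-Q(Z^{\rm even})=\widetilde\Upsilon*\widetilde\Upsilon$. By \eqref{mass}, its mass is a difference of consecutive values of $(hv\Psi_y)_j(X)$. This term gives $\cN_2$. Next,
\[
Z^{\rm even}-\cZ(p)=\big(\widetilde V^{\rm even}-\cV_1p,\ \delta\varphi-\ell_{\cdot+1},\ \partial_t\varphi-s+\partial_tz(p),\ 0\big),
\]
so that $Q(Z^{\rm even})-Q(\cZ(p))=\widetilde Z*\widetilde Y$. What is left is
\[
Q(\cZ(p))+D\cS(0)\big(\cZ(p)-\cZ_1p\big)=\cS(\cZ(p))-D\cS(0)\cZ_1p .
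\]
This is the nonlinear part of $\cS\circ\cZ$, and by \eqref{train} it has the form $p*\delta s$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Let $l_i$ be the space-time $L^2$ norm of $Z$ over $i<t<i+1$. The derivatives lost in Proposition~\ref{p:lin} are recovered by the following damping estimate, which is proved in the next subsection.

\begin{prop}\label{p:damp}
For any $N\ge6$ there are positive $\epsilon$, $C$ such that every smooth compactly supported solution of \eqref{NL} on $[0,T]$, $T\in\mathbb N$, with $\cE:=\max_{i<T}e_i\le\epsilon$ satisfies
\[
\cE\le C\big(e_0+\max_{i<T}l_i\big).
\]
\end{prop}

It suffices to prove Theorem~\ref{th:main} for $m\ge16$ and $\sigma\le1/40$, with $3\sigma$ in place of $\sigma$ and $W^{m-2,\infty}$ in place of $W^{m,\infty}$. Choose $N$ with $(m+1)/(N-2)\le\sigma/2$. Suppose that the solution exists on $[0,T]$, with $T\ge1$ an integer, and that $\cE\le\epsilon$ for some small $\epsilon$. For real $T'\in[1,T]$ put
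\[
\mathsf M(T')=\sup_{t\le T'}\Big(\langle t\rangle^{\frac14-3\sigma}\|\widetilde Z\|_m+\langle t\rangle^{\frac12-\sigma}\|\widetilde\Xi\|_m+\langle t\rangle^{\frac34-3\sigma}\|\partial_y\widetilde Z\|_m+\langle t\rangle^{1-5\sigma}\|\widetilde Y\|_m\Big).
\]
By the Sobolev inequality in $x$ and Agmon's inequality in $y$, the derivatives of $\widetilde Z$ of order at most $m-1$ are bounded pointwise by
\begin{equation}\label{agmon}
C\|\widetilde Z\|_m^{1/2}\|\partial_y\widetilde Z\|_m^{1/2}\le C\,\mathsf M\langle t\rangle^{-\frac12+3\sigma}.
\end{equation}
Lemma~\ref{l:nf} therefore gives, for $t\le T'$ and with $\mathsf M=\mathsf M(T')$,
\begin{align*}
\|\cN_1\|_{L^1}&\lesssim\mathsf M^2\langle t\rangle^{-\frac54+8\sigma},&
\|(\cN_2,\varrho)\|_{L^1}&\lesssim\mathsf M^2\langle t\rangle^{-1+2\sigma},\\
\|\cN_3\|_{L^1}&\lesssim\mathsf M^2\langle t\rangle^{-\frac34+4\sigma},&
\textstyle\sum_i\|\cN_i\|_9&\lesssim\mathsf M^2\langle t\rangle^{-1+4\sigma}.
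\end{align*}
The first of these bounds is integrable in time.

Apply Proposition~\ref{p:lin} to $\chi(t)(\widetilde V,\widetilde\psi)$, where $\chi=0$ near $t\le0$ and $\chi=1$ for $t\ge1$. The cutoff creates a source of size $O(\cE_0)$, supported in a fixed compact set, which we add to $\cN_1$. For $\partial_y\widetilde Z$ and $\widetilde Y$ we use the $L^2$ norm of $\cN_3$ when $t'>t/2$. In all other cases we use its $L^1$ norm. We obtain
\begin{multline}\label{low}
\langle t\rangle^{\frac14-2\sigma}\|\widetilde Z\|_0+\langle t\rangle^{\frac12}\|\widetilde\Xi\|_0+\langle t\rangle^{\frac34-2\sigma}\|\partial_y\widetilde Z\|_0\\
+\langle t\rangle^{1-\frac92\sigma}\|\widetilde Y\|_0+\langle t\rangle^{\frac12-3\sigma}\|\widetilde\psi\|_{L^\infty}\lesssim\cE_0+\mathsf M^2 .
\end{multline}
The first four exponents are at most $1$, and they exceed those in $\mathsf M$ by at least $\sigma/2$. On each unit time interval, the four quantities are $O(\cE)$ in $H^{N-2}$. Interpolating to $H^{m+1}$, which controls $\sup_t\|\cdot\|_m$, gives
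\[
\mathsf M(T')\lesssim\cE+\cE_0+\mathsf M(T')^2 .
\]
Since $\mathsf M$ is continuous and $\mathsf M(1)\lesssim\cE$, we conclude that $\mathsf M(T)\lesssim\cE+\cE_0$.

Now \eqref{low} gives $l_i\lesssim\cE_0+\cE^2$, and Proposition~\ref{p:damp} yields $\cE\lesssim\cE_0+\cE^2$. So $\cE\le C_1\cE_0$, with $C_1$ independent of $T$. If $\epsilon_0$ is small, Proposition~\ref{p:local} extends the solution to $[0,T+1]$ with $e_T\le C_0C_1\cE_0\le\epsilon$. By induction, the solution is global and $\mathsf M\lesssim\cE_0$ for all times. The decay estimates follow from the definition of $\mathsf M$, from \eqref{agmon} and from \eqref{low}, because $(V^\sharp,\psi^\sharp)$ is quadratic in $p$. \qed

\subsection{Proof of Proposition~\ref{p:damp}}

\emph{Weights.} Fix $\gamma_1>0$ with $e^{\gamma_1}\ge2C_0$. By Corollary~\ref{c:index}, \eqref{hf} holds for $\gamma\in[-\theta/2,\gamma_1]$. It remains true when $\gamma$ is a smooth function of $t$ with values in this interval, provided $|\gamma'|\le\epsilon_1^2$ for some small $\epsilon_1$. To see this, use a quadratic partition of unity in time on the scale $1/\epsilon_1$ and freeze $\gamma$ on each piece. The errors are $O(\epsilon_1)\tn W_1$, and are absorbed.

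Fix such a function $\gamma_*$, equal to $-\theta/2$ for $t\le0$ and to $\gamma_1$ for large $t$. Given $i_0<T$, let $\gamma(t)=\gamma_*(t-i_0)$ and $\omega(t)=\exp(-\int_{i_0}^t\gamma)$. By Proposition~\ref{p:local} we may assume $T\geq3$. Let $\chi_T$ be a cutoff supported in $[\frac12,T-\frac12]$ and equal to $1$ on $[1,T-1]$, and put $\varpi=\chi_T\omega$. Set
\[
\mathbf E^2=\sum_{i<T}\omega(i)^2e_i^2,\qquad
\mathbf R=\omega(0)e_0+\omega(T)e_{T-1}+\mathbf E_-+\epsilon\,\mathbf E,
\]
where $\mathbf E_-$ is defined as $\mathbf E$ with $N-1$ in place of $N$. We claim that $\mathbf E\lesssim\mathbf R$.

\emph{Tangential derivatives.} In non-conservative form, the interior equation of \eqref{NL} is
\begin{equation}\label{quasi}
L'V=(\Psi_t+\Psi_x\A+\Psi_y\B)\bU'+Q_*(x,V,\nabla\Psi),
\end{equation}
where $Q_*$ is smooth and at least quadratic in $(V,\nabla\Psi)$. Here $L'$ is the $O(\epsilon)$-perturbation of $L$ given by
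\[
\cT_0=\partial_t+\frac{u-\Psi_t-v\Psi_y}{J}\partial_x+v\partial_y,\qquad
\cT_1=\frac{\sqrt h}{J}\partial_x,\qquad
\cT_2=\sqrt h\Big(\partial_y-\frac{\Psi_y}{J}\partial_x\Big),
\]
and we cut off $L'-L$ outside the support of $\chi_T$. Let $\partial$ be a derivative of order $N-1$ in $(t,y)$, and let $W=\partial(V-\Psi\bU')$. The first term on the right of \eqref{quasi} is $L(\Psi\bU')$, so
\[
L'W=\partial Q_*+[L'-L,\partial]V-(L'-L)(\partial\Psi\,\bU').
\]
By the Sobolev product rules, this is $O(\epsilon e_i)$ in $H^1$ over $i<t<i+1$. The jump conditions in \eqref{NL} say that
\begin{equation}\label{nljump}
[q(V)]-[H]\,(\partial_t\psi,\ 0,\ H_*\partial_y\psi)
\end{equation}
is at least quadratic in $\nabla\psi$ and the traces of $V$. It is thus $O(\epsilon e_i)$ in $H^N$, and $\mathfrak B\partial V$ is $O(\epsilon e_i)$ in $L^2$. Finally, $\tn{\varpi\,\partial\Psi\,\bU'}_1+\tn{\varpi W}_0\lesssim\mathbf E_-$. Since
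\[
(L'+\gamma(t))(\varpi W)=\varpi L'W+\chi_T'\omega W,
\]
estimate \eqref{hf} gives $\tn{\varpi\partial V}_1\lesssim\mathbf R$. This controls the tangential derivatives of order $N$ of $\varpi V$ and of its traces. By \eqref{nljump}, it follows that $\|\varpi(\delta\psi,\partial_t\psi,\partial_y\psi)\|_{H^N}\lesssim\mathbf R$.

\emph{Normal derivatives.} By \eqref{quasi}, we now have $\|(L'+\gamma(t))(\varpi V)\|_{H^N}\lesssim\mathbf R$. Put $\phi=\partial_x^N(\varpi V)$ and $\mathbf T=\|\nabla_{t,y}(\varpi V)\|_{H^{N-1}}$. Differentiating $N-1$ and $N$ times in $x$ gives
\[
\|\A\phi\|_{L^2}+\|(L'+\gamma(t)+N\A')\phi\|_{L^2}\lesssim\mathbf T+\mathbf R .
\]
Pair the second expression with $\chi(x)\phi$, where $\chi\ge0$ is supported in $(0,X)$ and $\chi(x_s)=1$. Up to $O(\epsilon)\|\phi\|_{L^2}^2$, the result is the quadratic form of the matrix
\[
\chi\big((N-\tfrac12)\A'+\E+\gamma(t)\big)-\tfrac12\chi'\A .
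\]
The kernel of $\A(x)$ is nontrivial only at $x_s$, and by \eqref{sonic} the form is at least $(N-1)\kappa$ on it. By compactness, the form becomes uniformly positive after adding a large multiple of $\A^2$. Hence $\|\phi\|_{L^2}\lesssim\mathbf T+\mathbf R$. By interpolation, for any $\epsilon_2>0$,
\[
\mathbf T\le\epsilon_2\|\phi\|_{L^2}+C(\epsilon_2)\|\varpi V\|_{L^2_xH^N_{t,y}} .
\]
The last norm is $O(\mathbf R)$, so $\|\varpi V\|_{H^N}\lesssim\mathbf R$. This proves the claim.

\emph{Conclusion.} By interpolation and the trace theorem, $\mathbf E_-\le\epsilon_2\mathbf E+C(\epsilon_2)\max_il_i$. For small $\epsilon$ and $\epsilon_2$, the claim therefore yields
\[
e_{i_0}\le C_2\big(e_0+\max_il_i+e^{-\gamma_1(T-i_0)}\cE\big),
\]
with $C_2$ independent of $i_0$ and $T$. Choose an integer $K$ with $C_22^{-K}\le\frac12$. For $K\le i<T$, Proposition~\ref{p:local} gives
\[
e_i\le C_0^Ke_{i-K}\le C_0^KC_2\big(e_0+\max_{i'}l_{i'}\big)+\tfrac12\cE .
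\]
For $i<K$ it gives $e_i\le C_0^ie_0$. Taking the maximum over $i$ completes the proof. \qed

\appendix

\section{Instability near onset}\label{s:onset}

We prove Theorem~\ref{th:onset}. Write $F=2+\tau^3$ with $\tau>0$ small, and consider the direction of $\zeta=(\tau,1)$. The entry $(G_0)_{aa}$ does not depend on $|\zeta|$. Let $A=H_+-H_-$. All constants below are independent of the wave.

Since $1-H_{\rm hom}=O(\tau^3)$, we have $A=O(\tau^3)$, and $H=1+O(A)$ on $I$. By \eqref{profile}, $H'=O(\tau^3)$, and so $X\gtrsim A/\tau^3$. Moreover $d=\tau^2+O(A)$. Thus $\zeta$ is hyperbolic, and
\[
S=\tau\big(1+O(A/\tau^2)\big),\qquad k_a\sim\Omega\sim\frac1{2\tau},\qquad
\dot x=\frac S\Omega\sim2\tau^2,\qquad\mathsf n=\frac{\dot x-w}{a}=-1+O(\tau^2).
\]
As a function of $H$, the ratio $(c-w)/a$ has value $F$ and derivative $1-F/2$ at $H=1$. So it equals $2+\tau^3+O(\tau^6)$ on $I$. Hence
\[
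1+\mathsf n^2+\frac{c-w}{a}\,\mathsf n=(1+\mathsf n)^2+\mathsf n\Big(\frac{c-w}a-2\Big)=-\tau^3+O(\tau^4).
\]
The exponent in the formula \eqref{explicit} for $\Gamma_a$ is therefore $\gtrsim\tau X\gtrsim A/\tau^2$.

At the shock, $w$, $H$ and $H_*$ are all $1+O(A)$. Cramer's rule gives
\[
\big(M(0)^{-1}M(X)\big)_{aa}=\frac{S(X)+\tau}{S(0)+\tau}\,\big(1+O(A)\big).
\]
Also $(S+\tau)/\sqrt{S\tau}=2+O((S/\tau-1)^2)=2+O(A^2/\tau^4)$, and $A^2/\tau^4=O(A/\tau)$. So
\[
\sqrt{\frac{S(0)}{S(X)}}\,\big(M(0)^{-1}M(X)\big)_{aa}=1+O(A/\tau).
\]
Altogether, $\log(G_0)_{aa}\ge C^{-1}A/\tau^2-CA/\tau$, which is positive for small $\tau$. By Lemma~\ref{l:alg}, $\cI_\gamma\ge(G_\gamma)_{aa}>1$ for some $\gamma>0$.

It remains to arrange \eqref{phase}. The derivative of $\int_I(k_a-k_v)\,\md x$ with respect to the time frequency is $t_v-t_a$. This is nonzero, because $\dot x\sim2\tau^2$ on the acoustic ray. So for any sequence $\eta_n\to+\infty$ we can choose $\tau_n=\tau\eta_n+O(1)$ such that \eqref{phase} holds. Proposition~\ref{p:nec} then proves Theorem~\ref{th:onset}. \qed

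\begin{rmk}\label{r:long}
For fixed $F\ge3$ this mechanism is absent for long waves: $\sup_\zeta\cI_0(\zeta)\to0$ as $H_-\to H_{\rm hom}$. Indeed, $M(0)^{-1}M(X)$ stays bounded, while $X\to\infty$ and so $\Gamma_v\to0$. For hyperbolic $\zeta$ one has $\tau^2>(H_+-H_+^{-2})\eta^2$. By the formula for $k_a$, $\mathsf n\ge0$ wherever $H\le H_+-H_+^{-2}$. For $F\ge3$ the limit of this threshold exceeds $H_{\rm hom}$, so this holds outside an interval of bounded length. On that interval, $1/\dot x\lesssim x^{-1/2}$. Hence \eqref{explicit} gives $\Gamma_a\to0$ uniformly in $\zeta$.
\end{rmk}

\end{document}
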